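\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
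\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\title[Separatedness of the moduli of stable pairs]{Separatedness of the moduli of stable pairs in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a stable pair over the fraction field of a discrete valuation ring has at most one stable limit, in every dimension and every residue characteristic. Thus the Koll\'ar--Shepherd-Barron--Alexeev moduli problem is separated over $\Z$. Our hypotheses concern only the special fibers, and the total spaces need not be $\Q$-Gorenstein. The main step is a two-term upper bound for the total weight of an arbitrary filtration on the section ring of a stable pair in characteristic $p$. We obtain it from the determinant of the Frobenius morphism, without resolution of singularities, vanishing theorems, or the minimal model program.
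\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic requirement of a moduli theory is that a one-parameter family have at most one limit. Matsusaka and Mumford proved this for smooth polarized varieties that are not ruled \cite{MM}, and Deligne and Mumford for stable curves \cite{DM}; both results hold over $\Z$. The higher-dimensional analogues of stable curves are the {\em stable pairs} of Koll\'ar, Shepherd-Barron, and Alexeev: projective semi-log canonical pairs with ample log canonical class \cite{KSB, Kol23}.

\subsection{Stable limits}

In characteristic zero, uniqueness of stable limits follows from Kawakita's inversion of adjunction \cite{Kaw}. That theorem shows that the total space of a stable family is log canonical, so the family is a relative log canonical model, and such models are unique \cite{Kol23}. Its proof uses log resolutions and vanishing theorems.

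In residue characteristic $p$, the same argument works for $F$-pure fibers by $F$-adjunction \cite{Sch}, and for surfaces when $p>5$ by the minimal model program for threefolds \cite{Pat, BMP}. But semi-log canonical singularities need not be $F$-pure, vanishing theorems fail, and resolutions in high dimension have been announced only in large characteristic \cite{PS}. Other parts of the theory do break down: Koll\'ar showed that the moduli of stable threefolds is not proper in characteristic $p$ \cite{Kol3}. To our knowledge, separatedness was open in dimension at least three. We prove it in general.

\subsection{Statement of results}

Let $O$ be a discrete valuation ring, and fix positive rational numbers $a_1,\dots,a_s$, with $s=0$ allowed. A {\em polarized model} over $O$ consists of a flat projective $O$-scheme $\cX$ of relative dimension $n\ge1$, an ample line bundle $\cL$, and closed subschemes $\cD_1,\dots,\cD_s$ that are flat over $O$ of pure relative dimension $n-1$. Write $X,L,D_j$ for the geometric special fibers, and $\Delta$ for the cycle $\sum a_j[D_j]$. We call the model {\em numerically stable} if $(X,\Delta)$ is a stable pair and $K_X+\Delta\equiv cL$ for some $c>0$.

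\begin{mainthm}
Suppose $O$ has residue characteristic $p>0$, and let $(\cX,\cL,\cD_j)$ and $(\cX',\cL',\cD'_j)$ be numerically stable models over $O$. Every isomorphism of generic fibers that identifies $\cL$ with $\cL'$ and each $\cD_j$ with $\cD_j'$ extends to an isomorphism $\cX\cong\cX'$.
\end{mainthm}

A stable family in the usual sense is a numerically stable model, with $\cL$ a multiple of $K_{\cX/O}+\sum a_j\cD_j$, and any isomorphism of the generic pairs preserves this polarization. Together with the known case of residue characteristic zero, we get the following.

\begin{theoremA}
Over any discrete valuation ring, an isomorphism between the generic fibers of two stable families of pairs extends to the families. Moreover, if $\cX$ and $\cX'$ are stable families without boundary over a noetherian scheme $T$, then $\mathrm{Isom}_T(\cX,\cX')$ is finite over $T$.
\end{theoremA}

Two models of the same generic fiber induce filtrations on the section rings of both special fibers, with opposite weights. Blum and Xu used this construction to prove separatedness for K-stable Fano varieties in characteristic zero \cite{BX}. These filtrations need not be finitely generated, so we must bound the weights of an arbitrary filtration $\cF$. Let $w_X(m)$ be the sum of its weights in degree $m$. The numbers $e(X)$ and $e(\Delta)$ below are normalized leading coefficients of weight functions, and $J(\cF)\ge0$ measures the gap between the largest and the mean weight; see \S\ref{ss:weights}.

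\begin{theoremB}
Let $(X,\Delta)$ be a stable pair of dimension $n$ over an uncountable algebraically closed field of characteristic $p$, and let $L$ be very ample with $K_X+\Delta\equiv cL$. For every filtration $\cF$ of $\bigoplus_mH^0(X,mL)$,
\[
 w_X(m)\le \frac{e(X)}{(n+1)!}\,m^{n+1}-\Bigl(\frac{cn}{n+1}\,e(X)-e(\Delta)+\frac{c}{n+1}\,J(\cF)\Bigr)\frac{m^n}{2\,n!}+o(m^n).
\]
\end{theoremB}

For finitely generated filtrations, this is a form of the K-stability of stable pairs, due to Odaka \cite{Oda} and made uniform by Boucksom, Hisamoto, and Jonsson \cite{BHJ}. Stability with respect to all filtrations was studied by Sz\'ekelyhidi \cite{Sze}, and Wang and Xu related weights to stable limits in \cite{WX}. Without finite generation there is no Hilbert polynomial. We compare degree $m$ with degree $pm$ instead, and the canonical class enters as the determinant of $F_*\cO$.

This requires information at non-divisorial valuations. Cascini, Musta\c{t}\u{a}, and Schwede expressed the log discrepancy of a divisor through the way a $p^{-e}$-linear map distorts its valuation. Canton \cite{Can} extended this to all semivaluations, and used compactness of the space of semivaluations in place of log resolutions. Both techniques appear in Section \ref{s:coords}.

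\subsection{Structure of the Paper}

Section \ref{s:notation} collects conventions and standard facts. In Section \ref{s:coords} we find, on a log canonical pair, finitely many coordinate systems that are adapted to all valuations. Section \ref{s:frob} proves the basic estimate for linear series. We deduce Theorem B in Section \ref{s:filt}, and the Main Theorem and Theorem A in Section \ref{s:main}.

\section{Notation and background}\label{s:notation}

\subsection{Conventions}
\begin{enumerate}
\item The field $k$ is uncountable and algebraically closed of characteristic $p>0$. Varieties over $k$ are integral.
\item Valuations on function fields are real-valued and trivial on $k$. A {\em divisorial} valuation is a positive rational multiple of $\ord_E$, for a prime divisor $E$ on a normal model. We write $v(D)$ and $v(\fa)$ for the value of $v$ on a $\Q$-Cartier divisor $D$ and on an ideal sheaf $\fa$.
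\item For $u=(u_1,\dots,u_d)$ in a function field $K$ of transcendence degree $d$, put $du=du_1\wedge\dots\wedge du_d$ and $\dlog u=du/(u_1\cdots u_d)$. We call $u$ a {\em $p$-basis} if $du\neq0$. Then $K/k(u)$ is finite separable, and for each power $q$ of $p$ the monomials $u^a$, $0\le a_i<q$, form a basis of $K$ over $K^q$.
\item For an affine variety $U$, the space $U^\beth$ consists of the semivaluations $\cO(U)\to[0,\infty]$ trivial on $k$, with the topology of pointwise convergence. It is compact.
\end{enumerate}
In any characteristic, every valuation on a function field is a pointwise limit of divisorial ones \cite{BJ}.

\subsection{Stable pairs}

A normal pair $(Y,B)$, with $B$ an effective $\Q$-divisor and $K_Y+B$ $\Q$-Cartier, is {\em log canonical} if every prime divisor on every normal model over $Y$ has non-negative log discrepancy. This is preserved by extension of algebraically closed fields, since a divisor violating it can be spread out and specialized.

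A {\em stable pair} $(X,\Delta)$ consists of a connected, reduced, equidimensional, $S_2$ projective scheme $X$ with only nodes in codimension one, and an effective $\Q$-divisor $\Delta$ with no component in the singular locus. We require that $K_X+\Delta$ be $\Q$-Cartier and ample, and that $(\bar X,D+\bar\Delta)$ be log canonical, where $\pi\colon\bar X\to X$ is the normalization and $D$ is the conductor \cite{Kol13}. The divisor $D$ is reduced, $K_{\bar X}+D+\bar\Delta=\pi^*(K_X+\Delta)$, and $\pi_*D$ is twice the reduced divisor $\pi(D)$. If $K_X+\Delta\equiv cL$, asymptotic Riemann--Roch gives
\begin{equation}\label{RR}
 h^0(X,mL)=\frac{(L^n)}{n!}m^n-\frac{c(L^n)-(\Delta\cdot L^{n-1})}{2(n-1)!}m^{n-1}+O(m^{n-2}).
\end{equation}
A {\em stable family} is a flat projective family with stable geometric fibers whose relative log canonical class is $\Q$-Cartier.

\subsection{b-divisors and linear series}

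Let $Z$ be a projective variety of dimension $d$. A {\em b-divisor} $\bB$ is a homogeneous real-valued function on the divisorial valuations of $k(Z)$. We set
\[ H^0(\bB)=\{f\in k(Z): v(f)+\bB(v)\ge0 \text{ for all divisorial } v\}. \]
We say $\bB$ is {\em Cartier} if it has the form $v\mapsto v(D)$ for a Cartier divisor $D$ on a normal projective model, and we then write $D$ for it. The terms $\Q$-Cartier and nef are used in the same way. Intersection numbers are computed on a common model. An effective $\Q$-Cartier b-divisor has non-negative intersection with $d-1$ nef ones, so intersection numbers of nef b-divisors are monotone. For nef $M$ and $P$ we have the Khovanskii--Teissier inequality \cite[\S1.6]{Laz}:
\begin{equation}\label{KT}
 (M^d)\,(P^d)^{d-1}\le (M\cdot P^{d-1})^d .
\end{equation}

A nonzero finite-dimensional subspace $V\subset k(Z)$ has a {\em moving part}, the nef Cartier b-divisor $M(V)\colon v\mapsto-\min_{f\in V}v(f)$. By a {\em linear series} we mean subspaces $W_m\subset k(Z)$, $m\ge1$, such that $W_mW_{m'}\subset W_{m+m'}$, such that $W_m\subset H^0(mA)$ for a fixed Cartier $A$, and such that the ratios of elements of $W_1$ generate $k(Z)$. We need Fujita approximation for these.

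\begin{theorem}[\cite{LM, KK}]\label{fujita}
For every linear series, $\vol(W_\bullet):=\lim_m d!\,\dim W_m/m^d$ exists and equals $\sup_m (M(W_m)^d)/m^d$.
\end{theorem}

\section{Coordinates on log canonical pairs}\label{s:coords}

In this section $(Y,B)$ is a projective log canonical pair of dimension $n$, and $K=k(Y)$. For a nonzero rational $n$-form $\omega$ and a valuation $v$, put
\[ \rho_\omega(v)=v(\dv(\omega)+B). \]
Then $\rho_{f\omega}(v)=v(f)+\rho_\omega(v)$. Suppose $v$ is a multiple of $\ord_E$. Let $g$ consist of a uniformizer and of units lifting a separating transcendence basis of $k(E)$. The form $\dlog g$ has a simple pole along $E$, so $-\rho_{\dlog g}(v)$ is the log discrepancy of $v$. Hence
\begin{equation}\label{lc}
 \rho_{\dlog g}(v)\le0 .
\end{equation}
For the trivial valuation, \eqref{lc} holds with any $p$-basis $g$. We now extend it to all valuations. Up to sign, the infimum below is the additive form of Temkin's K\"ahler seminorm \cite{Tem}.

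\begin{proposition}\label{all valuations}
For every valuation $v$ on $K$, we have $\inf_u\rho_{\dlog u}(v)\le0$, where $u$ runs over the $p$-bases of $K$.
\end{proposition}
\begin{proof}
Suppose the infimum is $\alpha>0$. Fix $\e>0$, and choose $u$ with $\rho_{\dlog u}(v)<\alpha+\e$. Let $\theta_i=u_i\,\partial/\partial u_i$. Replacing $u_i$ by $f$ multiplies $\dlog u$ by $\theta_i(f)/f$, so $v(\theta_if)\ge v(f)-\e$ for all $f\in K$.

Write $f=\sum_a\psi_a(f)^pu^a$ with $0\le a_i<p$. The term indexed by $a$ equals $\prod_i\bigl(1-(\theta_i-a_i)^{p-1}\bigr)f$, so its value is at least $v(f)-n(p-1)\e$. Iterating, for each power $q$ of $p$ we obtain
\begin{equation}\label{cartier}
 f=\sum_{0\le a_i<q}f_a^{\,q}u^a,\qquad v(f_a^{\,q}u^a)\ge v(f)-n(q-1)\e,
\end{equation}
where each $f_a$ is the image of $f$ under a composite of the maps $\psi_b$. (The case $a=0$ says that $A(v;\psi_0)\le n\e$ in the notation of \cite{Can}.)

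Choose nonzero generators $x_1,\dots,x_N$ of $K$ such that $\rho_{\dlog u}(w)$ is a continuous function of $w(x_1),\dots,w(x_N)$. This is possible because a multiple of $\dv(\dlog u)+B$ is a difference of very ample divisors.

\smallskip\noindent\textbf{Claim:} The $x_j$ lie in a finite-dimensional subspace $V\subset K$ stable under all $\psi_a$.

\smallskip\noindent{\em Proof of claim} (cf.\ \cite{And, Bli}). For each prime divisor $E\subset Y$, the ring $\cO_{Y,E}$ is finite over its $p$-th powers. So there is $c_E$ with $\ord_E\psi_a(f)\ge\ord_E(f)/p-c_E$ for all $a$ and $f$. For all but finitely many $E$, the $\psi_a$ preserve $\cO_{Y,E}$ and the $x_j$ lie in it. Take $V=H^0(Y,G)$, where $G$ is a large multiple of the sum of the remaining divisors. \hfill$\boxtimes$

\smallskip
The space $V$ has a basis compatible with its filtration by the values of $v$. Approximating $v$ on this basis, on the $u_i$, and on the $x_j$, we find a divisorial valuation $w$ such that $w\ge v-\e$ on $V$, $|w-v|\le\e$ on the $u_i$ and $x_j$, and $\rho_{\dlog u}(w)\ge\alpha-\e$. For $x=x_j$ all the $x_a$ lie in $V$, so \eqref{cartier} gives
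\begin{equation}\label{cartier w}
 w(x_a^{\,q}u^a)\ge w(x)-(2n+2)q\e\qquad\text{for all $q$ and $a$.}
\end{equation}

Let $\Phi\colon K\to K[\![z_1,\dots,z_n]\!]$ be the $k$-algebra map that is the identity modulo $(z)$ and sends $u_i$ to $u_i(1+z_i)$. Given a multi-index $\beta\neq0$, choose $q$ with $|\beta|<q\le p|\beta|$. The coefficient of $z^\beta$ in $\Phi(x)$ is $\sum_a\binom a\beta x_a^{\,q}u^a$. By \eqref{cartier w}, its $w$-value is at least $w(x)-(2n+2)p\e|\beta|$.

Fix a rational $\delta$ with $(2n+2)p\e<\delta<(2n+3)p\e$. Let $\mathcal T$ be the ring of series $\sum c_\beta z^\beta$ with $w(c_\beta)+\delta|\beta|\to\infty$, and let $\tilde w=\min_\beta(w(c_\beta)+\delta|\beta|)$ be its Gauss valuation. We have shown that $\Phi(x_j)\in\mathcal T$ and $\tilde w(\Phi(x_j))=w(x_j)$. Thus $w'=\tilde w\circ\Phi$ is a valuation on $K$, and $\rho_{\dlog u}(w')=\rho_{\dlog u}(w)$.

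The valuation $\tilde w$ is Abhyankar on $K(z)$, hence on the finite extension $K(z)\Phi(K)$, hence on the subfield $\Phi(K)$. Its values are rational, so $w'$ is divisorial or trivial. Choose $g$ satisfying \eqref{lc} for $w'$. Since $\Phi\circ\theta_i=(1+z_i)\partial_{z_i}\circ\Phi$, we have $w'(\theta_if)\ge w'(f)-\delta$ for all $f\in K$. From $\dlog g=\det(\theta_ig_j/g_j)\dlog u$ we conclude
\[ 0\ge\rho_{\dlog g}(w')\ge\rho_{\dlog u}(w')-n\delta\ge\alpha-\e-n\delta . \]
This is false for small $\e$.
\end{proof}

Next we make the choice of coordinates uniform. Fix $r$ such that $r(K_Y+B)$ is Cartier. Let $\fj$ be the ideal such that $\fj\cdot\cO_Y(r(K_Y+B))$ is the image of $(\Omega^n_Y)^{\otimes r}$. Let $\fb$ be the ideal of the singular locus, and put $\fs=\fj\fb$. On the smooth locus, $\fs=\cO_Y(-rB)$.

Fix a finite affine cover of $Y$, and algebra generators for each chart $U$. A {\em standard basis} on $U$ is a $p$-basis consisting of such generators. If $v$ is centered on $U$, then
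\begin{equation}\label{standard}
 \min_x\rho_{dx}(v)=v(\fj)/r,
\end{equation}
where $x$ runs over the standard bases on $U$.

\begin{proposition}\label{uniform}
For each $T\ge0$ there is a finite set of pairs $(y,a)$, with $y$ a $p$-basis of $K$ and $a\in\Z^n$, such that for every valuation $v$ on $K$ one of these pairs satisfies
\[ v(y_i)\ge a_i\ \text{ for all $i$},\qquad \rho_{dy}(v)-\sum_i a_i\le n+1+\max\{0,\,v(\fs)/r-T\}. \]
\end{proposition}
\begin{proof}
By compactness, it suffices to treat the valuations in a neighborhood of a given $\zeta\in U^\beth$. Let $\xi\in U$ be the prime ideal $\zeta^{-1}(\infty)$.

If $\xi$ is the generic point, Proposition \ref{all valuations} gives $y$ with $\rho_{dy}(\zeta)-\sum\zeta(y_i)<1$. Take integers with $\zeta(y_i)-1\le a_i<\zeta(y_i)$. Then $\zeta(y_i)>a_i$ and $\rho_{dy}(\zeta)-\sum a_i<n+1$, and these inequalities persist near $\zeta$.

If $\xi$ is a singular point, then $v(\fb)>rT$ near $\zeta$, so $v(\fj)/r\le v(\fs)/r-T$. By \eqref{standard}, the standard bases with $a=0$ suffice.

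Finally, let $\xi$ be smooth and not generic. As $k$ is perfect, there is $y\in\cO(U)^n$ such that $y_1$ vanishes at $\xi$ and $dy$ generates $\Omega^n_{Y,\xi}$. For standard $x$, the function $dx/dy$ is regular at $\xi$, so $v(dx/dy)\ge-C$ near $\zeta$ for some constant $C$. By \eqref{standard}, $\rho_{dy}(v)\le v(\fs)/r+C$ there. Take $a_1\ge C+T$ and $a_i=0$ for $i>1$. Since $\zeta(y_1)=\infty$, we have $v(y_1)>a_1$ near $\zeta$.
\end{proof}

\section{A Frobenius estimate for linear series}\label{s:frob}

Let $Z$ be a normal projective variety of dimension $d=n+1\ge2$, let $K=k(Z)$, and let $W_\bullet$ be a linear series. The nef b-divisors $P_\ell=M(W_{\ell!})/\ell!$ increase with $\ell$ and are bounded above. Therefore
\[ \deg G=\lim_{\ell\to\infty}(P_\ell^n\cdot G) \]
exists for nef $G$, and so for all $\Q$-Cartier $G$. It is linear, depends only on the numerical class of $G$, and is non-negative when $G\ge0$.

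Call a b-divisor $\bB$ {\em bounded} if $|\bB|\le A$ for some Cartier $A$. In that case we define finite-dimensional spaces
\[ W_m(\bB)=\bigcup_\ell H^0(mP_\ell+\bB),\qquad h(m,\bB)=\dim W_m(\bB). \]
Note that $W_m\subset W_m(0)$. The effect of a Cartier twist can be computed on a very general hyperplane section, cf.\ \cite{Jow}.

\begin{lemma}\label{twist}
Let $G$ and $A\ge0$ be Cartier, let $\mathcal B$ be a countable set of bounded b-divisors, and let $\e>0$. There is $\delta>0$ such that, for all large $m$ and all $\bB\in\mathcal B$ with $|\bB|\le\delta mA$,
\[ \Bigl|h(m,\bB+G)-h(m,\bB)-\deg(G)\frac{m^n}{n!}\Bigr|\le\e m^n. \]
\end{lemma}
\begin{proof}
The $G$ for which the statement holds, for all $A$, $\mathcal B$, and $\e$, form a group. So we may assume $G=-A'$ with $A'$ very ample on a normal projective model $Z'$. Enlarging $A$, we may assume it is nef. As $P_1$ is big, there is a nonzero $s\in H^0(bP_1-A)$ for some integer $b>0$. Fix a small rational $\delta>0$.

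For each $m$, $\ell$, and $\bB\in\mathcal B$, the space $H^0(mP_\ell+\bB-A')$ is defined by the conditions at the prime divisors of $Z'$ and at finitely many other valuations, since the former already define a finite-dimensional space. Let $H=A'+\dv(g)$ be a very general member of $|A'|$. It is a prime divisor containing none of the centers of these countably many other valuations. Also $\ord_H$ vanishes on $s$, $A$, $A'$, the $P_\ell$, and the members of $\mathcal B$. It follows that the restriction map $W_m(\bB)\to k(H)$ has kernel $g\cdot W_m(\bB-A')$, so
\[ h(m,\bB)-h(m,\bB-A')=\dim W_m(\bB)|_H. \]
If $|\bB|\le\delta mA$ and $j=\lceil\delta m\rceil$, then
\[ s^jW_{m-bj}\subset W_m(\bB)\subset W_m(\delta mA). \]
Both $W_m|_H$ and $W_m(\delta mA)|_H$ are linear series on $H$. Since $H$ is very general, $(M(V|_H)^n)=(M(V)^n\cdot A')$ whenever $V$ is one of the spaces $W_m$ or $W_m(\delta mA)$. By Theorem \ref{fujita}, the first series has volume $\deg A'$, and the second has volume at most $\sup_\ell((P_\ell+\delta A)^n\cdot A')=\deg A'+O(\delta)$. These bounds do not involve $\bB$, and the lemma follows.
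\end{proof}

\begin{definition}
A $\Q$-Cartier b-divisor $K_0$ is {\em subcanonical} if there are a nonzero rational $d$-form $\eta$ and finitely many $p$-bases of $K$ with the following property: for every divisorial valuation $v$, one of these $p$-bases $u$ has $v(u_i)\ge0$ for all $i$, and $v(\eta/du)\ge K_0(v)$.
\end{definition}

\begin{proposition}\label{frobenius}
Let $K_0$ be subcanonical, $\bB$ bounded, and $G\ge0$ Cartier, with $\bB+G\ge0$. Let $\vol_m$ be the volume of the linear series $i\mapsto W_{im}(i(\bB+G))$. Then
\[ h(m,\bB)\le\frac{\vol_m}{(n+1)!}-\deg\bigl(G+\tfrac12K_0\bigr)\frac{m^n}{n!}+o(m^n). \]
\end{proposition}
\begin{proof}
Adding a principal divisor to $K_0$, we may assume $\eta=dx$ for a $p$-basis $x$. Pass to a normal projective model on which all members of the given $p$-bases $u$ are morphisms to $\PP^1$, and let $\Pi_u$ be the sum of the polar divisors of the $u_i$. Choose a very ample $A$ such that every $A-(p-1)\Pi_u$ is globally generated, and a basis $g_1,\dots,g_N$ of $H^0(A)$. Consider the $K$-linear map
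\[ \sigma\colon K^N\to F_*K,\qquad (f_i)\mapsto\sum f_i^pg_i. \]
Let $Q\subset K$ be the $k$-span of its $p^d\times p^d$ minors with respect to the basis $(x^a)$.

\smallskip\noindent\textbf{Claim:} The map $\sigma$ is surjective, and $M(Q)\ge p^n\bigl(A+\frac{p-1}2K_0\bigr)$.

\smallskip\noindent{\em Proof of claim.} Given $v$, take $u$ as in the definition. Then $v(\Pi_u)=0$, so there is $g\in H^0(A-(p-1)\Pi_u)$ with $v(g)=-v(A)$. The elements $gu^a$, $0\le a_i<p$, lie in $H^0(A)$ and form a basis of $F_*K$. So $\sigma$ is surjective, and the determinant $\Theta$ of this basis lies in $Q$. We have
\[ \Theta^p=g^{p^d}(du/dx)^{p^d(p-1)/2}. \]
Indeed, $\Theta^p$ is a determinant over $K^p$, and may be computed in $K\otimes_{K^p}K\cong K[z]/(z_1^p,\dots,z_d^p)$. On the associated graded ring for the ideal $(z)$, the element $g$ acts as a scalar, and the change from $x$ to $u$ acts through the Jacobian matrix. The determinant of this representation of $GL_d$ is a power of $\det$, and scalar matrices show that the exponent is $p^d(p-1)/2$. Hence $-v(\Theta)\ge p^n\bigl(v(A)+\frac{p-1}2K_0(v)\bigr)$. \hfill$\boxtimes$

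\smallskip
Choose a full flag in $\ker\sigma$. On a higher model it extends to a flag of subbundles $\cK_i\subset\cO^N$, with $\cK_i/\cK_{i-1}\cong\cO(G_i)$ for $1\le i\le N-p^d$. Then $-\sum G_i\sim M(Q)$.

Let $\bB'$ be bounded. The flag filters $W_m(\bB')^N\cap\ker\sigma$, and the $i$-th quotient embeds in $W_m(\bB'+G_i)$. Also, $\sigma$ maps $W_m(\bB')^N$ into $W_{pm}(p\bB'+A)$. As $k$ is perfect, counting dimensions gives
\begin{equation}\label{one step}
 h(pm,p\bB'+A)\ge N\,h(m,\bB')-\sum_i h(m,\bB'+G_i).
\end{equation}

Put $\bB_j=p^j(\bB+G)-G$, so that $\bB_0=\bB$ and $\bB_{j+1}=p\bB_j+(p-1)G$. We have $|\bB_j|\le p^jA_0$ for a fixed Cartier $A_0$. Thus, once $m$ is large, Lemma \ref{twist} applies to the pairs $(p^jm,\bB_j)$ for all $j\ge0$ at once. Apply \eqref{one step} to $(p^jm,\bB_j)$. Then use Lemma \ref{twist} for the twists $G_i$ on the right, and for the twist $A-(p-1)G$ of $\bB_{j+1}$ on the left. By the claim, the terms in $\deg A$ cancel. With $\gamma=\deg(G+\frac12K_0)$, we get, for any $\e>0$, all large $m$, and all $j\ge0$,
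\[ h(p^{j+1}m,\bB_{j+1})\ge p^d\,h(p^jm,\bB_j)+(p-1)(\gamma-\e)\frac{(p^{j+1}m)^n}{n!}. \]
Divide by $p^{d(j+1)}$ and sum over $j$. Since $\sum_j(p-1)p^{-(j+1)}=1$ and $\bB_j\le p^j(\bB+G)$,
\[ h(m,\bB)+(\gamma-\e)\frac{m^n}{n!}\le\limsup_{j\to\infty}\frac{h(p^jm,\bB_j)}{p^{dj}}\le\frac{\vol_m}{d!}. \qedhere \]
\end{proof}

\section{Filtrations on stable pairs}\label{s:filt}

\subsection{Weights}\label{ss:weights}

Let $(X,\Delta)$ and $L$ be as in Theorem B, and put $S_m=H^0(X,mL)$. A {\em filtration} is a decreasing family of subspaces $\cF^\lambda S_m$, $\lambda\in\Z$, such that $\cF^\lambda S_m\cdot\cF^{\lambda'}S_{m'}\subset\cF^{\lambda+\lambda'}S_{m+m'}$, and such that $\cF^{-Cm}S_m=S_m$ and $\cF^{Cm}S_m=0$ for some $C$ and all $m\ge1$. The {\em weights} of a filtered vector space are the integers $\lambda$, counted with multiplicity $\dim\cF^\lambda/\cF^{\lambda+1}$.

For a closed subscheme $\Gamma\subset X$, give $S_m|_\Gamma$ the image filtration, and let $w_\Gamma(m)$ be the sum of its weights. If $\Gamma$ is a variety of dimension $j$, let
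\[ e(\Gamma)=\lim_{m\to\infty}\frac{(j+1)!\,w_\Gamma(m)}{m^{j+1}},\qquad \lambda(\Gamma)=\sup\Bigl\{\frac\lambda m:\cF^\lambda S_m|_\Gamma\ne0\Bigr\}. \]
We extend $e$ linearly to cycles, and define
\[ J(\cF)=\sum_\Gamma\Bigl(\lambda(\Gamma)\,(L^n\cdot\Gamma)-\frac{e(\Gamma)}{n+1}\Bigr), \]
where $\Gamma$ runs over the components of $X$. Each summand is $(L^n\cdot\Gamma)$ times the difference between the largest and the mean normalized weight on $\Gamma$, so it is non-negative.

To {\em shift} $\cF$ is to add $bm$ to all weights in degree $m$, for a fixed $b\in\Z$. This adds $b(j+1)(L^j\cdot\Gamma)$ to $e(\Gamma)$ and does not change $J(\cF)$. After a shift, $\cF$ is {\em positive}, meaning that $\cF^mS_m=S_m$ for all $m$. We then put
\[ W_m=\bigoplus_{\lambda\ge0}\cF^\lambda S_m\,\tau^\lambda\subset H^0(X\times\A^1,mL), \]
where $\tau$ is the coordinate on $\A^1$. Since $W_m$ contains $S_m\oplus S_m\tau$, it defines an immersion $\phi_m$ of $X\times\A^1$ in a projective space. Moreover,
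\begin{equation}\label{dim W}
 \dim W_m|_{\Gamma\times\A^1}=w_\Gamma(m)+\dim S_m|_\Gamma .
\end{equation}
When $\Gamma$ is a variety, Theorem \ref{fujita} now shows that $e(\Gamma)$ exists, and that it is the limit of $m^{-j-1}\deg\overline{\phi_m(\Gamma\times\A^1)}$ along $m=\ell!$.

\begin{lemma}\label{lower}
Let $\Gamma\subset X$ be a closed subscheme of pure dimension $j$, and let $\e>0$. For all sufficiently large and divisible $m$,
\[ w_\Gamma(m)\ge\bigl(e([\Gamma])-\e\bigr)\frac{m^{j+1}}{(j+1)!}. \]
\end{lemma}
\begin{proof}
We may assume $\cF$ is positive. The algebra generated by $W_{\ell!}|_{\Gamma\times\A^1}$ is the homogeneous coordinate ring of the scheme-theoretic closure of $\phi_{\ell!}(\Gamma\times\A^1)$. The degree of this scheme is the degree of its cycle, which is $(e([\Gamma])+o(1))(\ell!)^{j+1}$ as $\ell\to\infty$. Now use \eqref{dim W} for large multiples $m$ of $\ell!$.
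\end{proof}

\subsection{The estimate on one component}

Assume $\cF$ is positive. Let $(Y,B)$ be a component of $(\bar X,D+\bar\Delta)$, and write $B=\sum b_iB_i$ with $0<b_i\le1$. Put $Z=Y\times\PP^1$ and $E=Y\times\{\infty\}$. We use the same letters for divisors and ideals on $Y$ and their pullbacks to $Z$. We write $e(Y)$, $\lambda(Y)$, and $e(B_i)$ for $e(\pi_*Y)$, $\lambda(\pi(Y))$, and $e(\pi_*B_i)$.

Choose a divisor representing $L$ on $Y$. The pullback of $W_\bullet$ is then a linear series on $Z$, and we use the notation of Section \ref{s:frob} for it. We have $P_\ell\ge L$, with equality over $Y\times\A^1$. In particular $\deg E=(L^n\cdot Y)$. By the description of $e$ above and the projection formula, $(P_\ell^{n+1})\to e(Y)$, and the intersection of $P_\ell^n$ with the strict transform of $B_i\times\PP^1$ tends to $e(B_i)$.

Let $\bB$ be the b-divisor with coefficient $-1$ along each $B_i\times\PP^1$, and $0$ along all other divisors over $Z$.

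\begin{proposition}\label{component}
With this notation,
\[ h(m,\bB)\le\frac{e(Y)\,m^{n+1}}{(n+1)!}-\Bigl(c\deg L+\sum_i(2-b_i)e(B_i)-(n+3)(L^n\cdot Y)\Bigr)\frac{m^n}{2\,n!}+o(m^n). \]
\end{proposition}
\begin{proof}
Let $\fs$, $\fb$, and $r$ be as in Section \ref{s:coords}. Put $\fc=\cO_Y(-\sum B_i)\cdot\fb^N$, with $N$ so large that $\fc^r\subset\fs$. For an integer $T\ge0$, define
\[ G_T(v)=\max\{0,\,v(\fc)-Tv(E)\},\qquad G_T'(v)=\max\{0,\,v(\fs)/r-Tv(E)\}. \]
The first is Cartier, since $G_T(v)=v(\fc)-v(\fc+\cO(-TE))$, and likewise the second is $\Q$-Cartier. We have $G_T\ge G'_T\ge0$, and their coefficients along $B_i\times\PP^1$ are $1$ and $b_i$. So $\bB+G_T\ge0$, and $\bB+G_T$ vanishes along every prime divisor of $Y\times\A^1$.

\smallskip\noindent\textbf{Claim:} $K_0=K_Y+B-G'_T-(n+3)E$ is subcanonical.

\smallskip\noindent{\em Proof of claim.} Write $K_Y=\dv(\omega)$, and take $\eta=\omega\wedge d\tau$. If $v(E)=0$, use $u=(x,\tau)$, where $x$ is a standard basis attaining \eqref{standard}. Then $v(\eta/du)=\rho_\omega(v)-v(\fj)/r\ge K_0(v)$. If $v(E)>0$, put $t=1/\tau$ and scale so that $v(t)=1$. Take $(y,a)$ from Proposition \ref{uniform} for the restriction of $v$ to $k(Y)$, and use $u=(y_1t^{-a_1},\dots,y_nt^{-a_n},t)$. Then
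\[ v(\eta/du)=\rho_\omega(v)-\rho_{dy}(v)+\textstyle\sum a_i-2\ge K_0(v). \]
In both cases $v(u_i)\ge0$ for all $i$, and only finitely many $u$ occur. \hfill$\boxtimes$

\smallskip
We apply Proposition \ref{frobenius} with $G=G_T$. The b-divisor $2G_T-G'_T$ is effective, with coefficient $2-b_i$ along $B_i\times\PP^1$. Since $K_Y+B\equiv cL$,
\[ \deg(2G_T+K_0)\ge c\deg L+\sum_i(2-b_i)e(B_i)-(n+3)(L^n\cdot Y). \]

It remains to bound $\vol_m$. The numbers $\deg G_T$ are non-negative and decrease with $T$, so $\e_T=\deg G_T-\inf_{T'}\deg G_{T'}$ tends to $0$. Let $M$ be $1/i$ times the moving part of $W_{im}(i(\bB+G_T))$. Then $M\le mP_\ell+G_T$ for all large $\ell$. Because $Y$ is normal, this space consists of sections of $imL$ on $Y\times\A^1$. So we also have $M\le mL+T'E\le mP_\ell+T'E$ for some integer $T'$. Therefore
\[ M\le mP_\ell+\min\{G_T,T'E\}=mP_\ell+G_T-G_{T+T'}. \]
Intersect with $P_\ell^n$, apply \eqref{KT}, and let $\ell\to\infty$. We get $(M^{n+1})\,e(Y)^n\le(m\,e(Y)+\e_T)^{n+1}$, where $e(Y)>0$. By Theorem \ref{fujita},
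\[ \vol_m\le e(Y)m^{n+1}+(n+1)\e_Tm^n+O(m^{n-1}). \]
This proves the proposition up to an error $\e_Tm^n/n!$, and $T$ was arbitrary.
\end{proof}

The next lemma is the usual comparison between the $I$ and $J$ functionals \cite{BHJ}.

\begin{lemma}\label{hodge}
We have $\displaystyle \deg L\ge\frac n{n+1}e(Y)+\frac1{n+1}\Bigl(\lambda(Y)(L^n\cdot Y)-\frac{e(Y)}{n+1}\Bigr)$.
\end{lemma}
\begin{proof}
Write $P=P_\ell=L+V$, where $V$ is supported over $\infty\in\PP^1$. Put $x_j=(V\cdot P^j\cdot L^{n-j})$. Zariski's lemma on divisors supported in a fiber gives $x_{j+1}-x_j=(V^2\cdot P^j\cdot L^{n-1-j})\le0$; see \cite{BHJ}. As $(L^{n+1})=0$ on $Z$, we have $(P^{n+1})=\sum_{j\le n}x_j$ and $(P^n\cdot L)=\sum_{j<n}x_j$. Hence
\[ (P^n\cdot L)-\frac n{n+1}(P^{n+1})=\sum_{j=0}^n\frac{x_j-x_n}{n+1}\ge\frac{x_0-x_n}{n+1}\ge\frac1{n+1}\Bigl(x_0-\frac{(P^{n+1})}{n+1}\Bigr). \]
Finally, $x_0$ is $(L^n\cdot Y)$ times the coefficient of $P_\ell$ along $E$, and this coefficient tends to $\lambda(Y)$.
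\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{RR}, a shift changes both sides by the same amount up to $O(m^{n-1})$. So we may assume $\cF$ is positive.

Let $\Gamma$ run over the prime components of $\pi(D)$ and of $\Delta$. The elements of $W_m$ that vanish on every $\Gamma\times\A^1$ embed in the direct sum, over the components $Y$, of the spaces $W_m(\bB)$. Thus
\[ w_X(m)\le\dim W_m\le\sum_Yh(m,\bB)+\sum_\Gamma e(\Gamma)\frac{m^n}{n!}+o(m^n). \]
Since $\pi_*D=2\pi(D)$, the cycle $\sum_Y\sum_i(2-b_i)\pi_*B_i$ equals $2\sum\Gamma-\Delta$. Proposition \ref{component} and Lemma \ref{hodge} therefore give the inequality of Theorem B, with an extra term $(n+3)(L^n)m^n/(2\,n!)$ on the right.

To remove this term, multiply all weights by an integer $N\ge1$; that is, replace $\cF^\lambda$ by $\cF^{\lceil\lambda/N\rceil}$. This multiplies $w_X$, $e$, and $J$ by $N$, and leaves the extra term unchanged. Divide by $N$, and let $N\to\infty$.
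\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

The isomorphism extends exactly when the closure of its graph maps isomorphically to $\cX$ and $\cX'$, and this can be checked after a faithfully flat base change. So we may assume $O$ is complete, with uncountable algebraically closed residue field $k$. Let $\varpi$ be a uniformizer, and identify the generic fibers. By flatness and \eqref{RR}, the constant $c$ is the same for both models.

Put $R_m=H^0(\cX,\cL^m)$ and $R'_m=H^0(\cX',\cL'^m)$. Replace $\cL$ and $\cL'$ by a common large power. Then they are very ample, both section rings are generated in degree one, and $R_m/\varpi R_m=S_m$ and $R'_m/\varpi R'_m=S'_m$ are the sections on the special fibers. It suffices to prove that $R'_m=\varpi^{bm}R_m$ for some $b\in\Z$ and all $m$.

\subsection{Two filtrations}

As in \cite{BX}, define
\[ \cF^\lambda S_m=\mathrm{im}(R_m\cap\varpi^\lambda R'_m\to S_m),\qquad \cF'^\lambda S'_m=\mathrm{im}(R'_m\cap\varpi^\lambda R_m\to S'_m). \]
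These are filtrations in the sense of \S\ref{ss:weights}, because both rings are generated in degree one.

\begin{lemma}\label{J zero}
We have $J(\cF)=J(\cF')=0$.
\end{lemma}
\begin{proof}
Choose a basis $(s_i)$ of $R_m$ such that $(\varpi^{-\lambda_i}s_i)$ is a basis of $R'_m$. The weights of $\cF$ in degree $m$ are the $\lambda_i$, and those of $\cF'$ are the $-\lambda_i$. So
\begin{equation}\label{opposite}
 w_X(m)+w_{X'}(m)=0.
\end{equation}
For large $m$, apply the same construction to the lattices $H^0(\cD_j,\cL^m)$ and $H^0(\cD'_j,\cL'^m)$. It gives filtrations with opposite weights on $S_m|_{D_j}$ and $S'_m|_{D'_j}$, which contain the images of $\cF$ and $\cF'$. Hence $w_{D_j}(m)+w_{D'_j}(m)\le0$. By Lemma \ref{lower},
\[ e(X)+e(X')\le0,\qquad e(\Delta)+e(\Delta')\le0. \]
Now add the inequalities of Theorem B for $\cF$ and $\cF'$, and use \eqref{opposite}. The terms of order $m^{n+1}$ force $e(X)+e(X')=0$. The terms of order $m^n$ then give
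\[ \frac c{n+1}\bigl(J(\cF)+J(\cF')\bigr)\le e(\Delta)+e(\Delta')\le0. \qedhere \]
\end{proof}

\subsection{Comparison of the models}

Let $\cY\to\cX$ be the normalization. Since $X$ is reduced, it is an isomorphism at the generic points of $X$, and $\varpi$ is a uniformizer there. The sections in $R'_1$ generate $\fa\cdot\cL$ on $\cY$, for a fractional ideal $\fa$ that is trivial on the generic fiber. Rescaling the identification of $\cL$ with $\cL'$ by a power of $\varpi$ only shifts the filtrations. So we may assume that the smallest order of $\fa$ along a component of $\cY_k$ is zero. Then $\fa\subset\cO_\cY$.

\begin{lemma}\label{unit ideal}
We have $\fa=\cO_\cY$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a component of $\cY_k$ along which $\fa$ has order zero. It is birational to a component of $X$, and we speak of the weights on that component as the weights on $\Gamma$.

Choose $s\in R'_1$ that does not vanish on $\Gamma$. Choose also $g\in R_{m_0}$, for some $m_0$, that lies in the conductor of $\cY\to\cX$ and does not vanish on $\Gamma$. Then $gs^m\in R_{m+m_0}\cap\varpi^{-C}R'_{m+m_0}$ with $C$ independent of $m$. Hence $\lambda(\Gamma)\ge0$.

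Suppose that $\fa$ vanishes at a closed point $y\in\Gamma$, and let $\fm\subset\cO_{\cY,y}$ be the maximal ideal. By the Artin--Rees lemma, there is $b\ge1$ with $(\fm^i:\varpi)\subset\fm^{i-b}$ for all $i\ge b$. Put $j=\lfloor m/2b\rfloor$. If $f\in R_m\cap\varpi^{-j}R'_m$, then $\varpi^jf\in\fm^m$, so $f\in\fm^{m-bj}$. Thus every element of $\cF^{-j}S_m$ vanishes to order at least $m/2$ at $y$ on $\Gamma$. Because $L$ is ample, this imposes at least $\e m^n$ conditions for some $\e>0$ and all large $m$. So a positive proportion of the weights on $\Gamma$ are below $-m/2b$. Since $\lambda(\Gamma)\ge0$, this gives $J(\cF)>0$, contradicting Lemma \ref{J zero}.

As $O$ is henselian, each connected component of $\cY$ has connected special fiber. So on each such component, either $\fa=\cO_\cY$ or $\fa\subset\varpi\cO_\cY$, and the first case occurs. The generic fiber of $\cX$ is connected, since $X$ is connected and reduced. If both cases occurred, some closed point of the generic fiber would lie in the image of a component of each kind. The order of $\fa$ at the corresponding point of $\cX$, with values in a finite extension of $O$, would be both zero and positive.
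\end{proof}

\begin{proof}[End of the proof of the Main Theorem]
Since $X$ is reduced, an element of $R_m[1/\varpi]$ lies in $R_m$ as soon as it has non-negative order along every component of $X$. Therefore $R'_m\subset R_m$. By Lemma \ref{unit ideal}, $R_1$ and $R'_1$ span the same lattice in the fiber of $\cL$ at any closed point of the generic fiber.

Exchanging the two models, we find $b\in\Z$ such that $\varpi^{bm}R_m\subset R'_m$ for all $m$, and such that $\varpi^bR_1$ and $R'_1$ span the same lattice at those points. Then $b=0$, and $R_m=R'_m$ for all $m$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The first statement is the Main Theorem in residue characteristic $p$, and is in \cite{Kol23} in residue characteristic zero. For the second, embed $\cX$ and $\cX'$ in projective bundles over $T$ by a sufficiently divisible multiple of their relative canonical classes. Every isomorphism respects these embeddings. So $\mathrm{Isom}_T(\cX,\cX')$ is a closed subscheme of the scheme of isomorphisms between the two projective bundles, and is affine and of finite type over $T$. By the first statement and the valuative criterion, it is also proper. Hence it is finite.
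\end{proof}

\end{document}
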